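# Junction solutions of a multi-well vector-valued minimization problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider entire minimizers $\mathbf u:\mathbb R^n\to\mathbb R^m$ of
$$\int \tfrac12|\nabla \mathbf u|^2+W(\mathbf u)\,dx,$$
where $W$ has finitely many wells whose surface tensions are the edge lengths of a non-degenerate simplex. Without symmetry of $W$, minimizers with a junction of three phases were known in the plane. We construct minimizers with a junction of $n+1$ phases in $\mathbb R^n$ for every $n$, including the tetrahedral junction in $\mathbb R^3$. We also prove that a minimizer with one blow-down limit of simplex type has a unique blow-down limit, approached at a power rate. No assumption is made on the one-dimensional connections. The main tool is an epiperimetric-type inequality for a boundary adjusted energy which tolerates an error that is not scale invariant. It also shows that almost minimizing partitions near a simplex cone are $C^{1,\alpha}$ images of that cone, in every dimension.

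**Keywords:** Allen–Cahn system; junction; minimal partition; epiperimetric inequality; regularity.

## 1. Introduction

This paper concerns minimizers of
$$J(\mathbf u;D)=\int_D \tfrac12|\nabla\mathbf u|^2+W(\mathbf u)\,dx,\qquad D\subset\mathbb R^n,\quad n\ge2, \tag{1.1}$$
where $W:\mathbb R^m\to[0,\infty)$ vanishes exactly on $A=\{\mathbf a_1,\dots,\mathbf a_N\}$, $N\ge 2$. A *minimizer* is a bounded $H^1_{\rm loc}$ map which minimizes under compactly supported perturbations. For smooth $W$ it solves $\Delta\mathbf u=\nabla W(\mathbf u)$.

The energy is not scale invariant. The map $\mathbf u(x/\varepsilon)$ minimizes
$$J_\varepsilon(\mathbf u;D)=\int_D\frac\varepsilon2|\nabla\mathbf u|^2+\frac1\varepsilon W(\mathbf u)\,dx .$$
Its subsequential $L^1_{\rm loc}$ limits as $\varepsilon\to0$ are called *blow-down limits*, and they describe minimizing partitions of $\mathbb R^n$. We ask whether the cone in which $n+1$ phases meet at a point is the blow-down limit of a minimizer, and whether such a limit can depend on the subsequence.

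### 1.1. Background of the problem

Junction solutions were first constructed under symmetry assumptions. Bronsard, Gui and Schatzman [8] treated the triple junction in the plane, Gui and Schatzman [15] the quadruple junction in $\mathbb R^3$, and Alikakos and Fusco [1] general reflection groups; see also [2]. These solutions minimize in an equivariant class, which fixes the position and orientation of the junction.

Symmetry was removed for $n=2$ by Alikakos and Geng [3] and by Sandier and Sternberg [20], who obtained a triple junction along a sequence of scales. Geng [14] then proved uniqueness of the blow-down limit in the planar problem. To my knowledge, neither existence nor uniqueness was known for the quadruple junction or its higher-dimensional analogues.

One obstacle is the regularity of the limiting partitions. For equal surface tensions, Taylor [22] proved $C^{1,\alpha}$ regularity near triple and quadruple junctions in $\mathbb R^3$. Simon [21] and Colombo, Edelen and Spolaor [11] treated the products of these cones with Euclidean spaces. Regularity results for immiscible fluids in higher dimensions were announced by White [24], but I know of no published proof for simplex junctions of five or more phases.

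The method used here has a counterpart in obstacle problems. Following Weiss [23] and Andersson, Shahgholian, Uraltseva and Weiss [5], Du and Zhou [12] proved an epiperimetric inequality for a semilinear vector-valued energy without scaling properties. They subtract the first variation of the model from a boundary adjusted energy and normalize by the distance $\delta$ to the model. They then keep the scale parameter below $\delta^2$, so that the non-homogeneous term disappears in the limit. Our excess decay argument for junctions uses a similar subtraction and normalization.

### 1.2. Basic assumptions and definitions

We assume that $W$ is locally Hölder continuous with exponent $\gamma_0\in(0,1]$, and that there are $c_0,q,M>0$ with
$$W\ge c_0\operatorname{dist}(\cdot,A)^q\ \text{ near }A,\qquad W(t\mathbf u)\ge W(\mathbf u)\ \text{ for } t\ge1,\ |\mathbf u|\ge M. \tag{1.2}$$
We enlarge $M$ so that it bounds the wells and the minimizer under consideration. The surface tensions are $\sigma_{ij}=d(\mathbf a_i,\mathbf a_j)$, where $d$ is the distance defined by the length $\int\sqrt{2W(\gamma)}\,|\gamma'|$. Our structural assumption is:

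**(S)** There are affinely independent points $\hat p_1,\dots,\hat p_N\in\mathbb R^{N-1}$ with $|\hat p_i-\hat p_j|=\sigma_{ij}$.

**Remark 1.1.** Condition (S) is automatic for $N=2$ and is the strict triangle inequality for $N=3$. For every $N$ it holds when the tensions are equal or nearly equal.

**Definition 1.2** *(Almost minimizing partitions).* For a partition $E=(E_1,\dots,E_N)$ into sets of locally finite perimeter, put
$$\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j,\qquad \mu=\sum_{i<j}\sigma_{ij}\mathcal H^{n-1}\llcorner\Sigma_{ij},\qquad P(E;D)=\mu(D),\qquad \mathbf a_E=\sum_i\mathbf a_i\chi_{E_i}.$$
We call $E$ a *$\Lambda$-minimizer* in $D$ if $P(E;B)\le P(F;B)+\Lambda|\{E\ne F\}|$ whenever $\{E\neq F\}\Subset B$ for a ball $B\Subset D$.

**Definition 1.3** *(Simplex cones).* Let $I\subset\{1,\dots,N\}$ have $k+1$ elements, $1\le k\le n$. Choose $p_i\in\mathbb R^n$, $i\in I$, with $|p_i-p_j|=\sigma_{ij}$. The *simplex cone* $\mathbf C$ is the partition with cells
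$$C_i=\{x:\ p_i\cdot x\ge p_j\cdot x\ \text{ for all }j\in I\},\qquad i\in I,$$
and with the remaining cells empty.

We also need points $p_j$ for $j\notin I$. Project $\hat p_j$ to the nearest point of $\operatorname{conv}\{\hat p_i\}_{i\in I}$, and shrink the projected points slightly towards the barycenter. This gives points $p_j$ in the relative interior of $\operatorname{conv}\{p_i\}_{i\in I}$ such that
$$|p_i-p_j|<\sigma_{ij}\qquad\text{if } i\ne j,\ \{i,j\}\not\subset I. \tag{1.3}$$
These points form a paired calibration in the sense of Lawlor and Morgan [17].

Put $v=\sum_i p_i\chi_{E_i}$. On $\Sigma_{ij}$ let $\nu$ be the normal pointing into $E_i$, and set
$$\nu_{ij}=(p_i-p_j)/\sigma_{ij},\qquad e=1-\nu\cdot\nu_{ij}.$$
Then
$$Dv=\nu_{ij}\otimes\nu\,\mu,\qquad \operatorname{div}v=(1-e)\mu,\qquad e\ge\tfrac12|\nu-\nu_{ij}|^2. \tag{1.4}$$
Equality holds in the last relation if $i,j\in I$. On all other interfaces $e\ge c>0$.

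**Definition 1.4** *(Boundary adjusted energy).* For an orthogonal matrix $O$, let
$$\mathcal E(x,r,O)=r^{1-n}\int_{B_r(x)}(1-\nu\cdot O\nu_{ij})\,d\mu=r^{1-n}\Big(P(E;B_r(x))-\int_{\partial B_r(x)}Ov\cdot\frac{y-x}{r}\,d\mathcal H^{n-1}(y)\Big),$$
where the inner trace of $v$ is used.

### 1.3. Main results and plan of this paper

Assume (1.2) and (S), and let $\mathbf C$ be any simplex cone.

**Theorem 1.5** *(Existence).* There are $\beta>0$, $C<\infty$ and an entire minimizer $\mathbf u$ of (1.1) such that
$$R^{-n}\int_{B_R}|\mathbf u-\mathbf a_{\mathbf C}|\,dx\le CR^{-\beta}\qquad\text{for all }R\ge1. \tag{1.5}$$

**Theorem 1.6** *(Uniqueness of the blow-down limit).* If $\mathbf a_{\mathbf C}$ is one blow-down limit of an entire minimizer $\mathbf u$, then (1.5) holds, with $C$ depending on $\mathbf u$.

**Theorem 1.7** *(Regularity).* There are $\alpha,\eta_0,r_0,C>0$, depending only on $n$ and $\sigma$, with the following property. Let $E$ be a $\Lambda$-minimizer in $B_1$, and suppose that for some $z\in\mathbb R^n$
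$$\eta^2:=|\{E\ne\mathbf C+z\}\cap B_1|+\Lambda\le\eta_0^2 .$$
Then there is a diffeomorphism $\Phi$ of $\mathbb R^n$ with $\|D\Phi-\mathrm{Id}\|_{C^{0,\alpha}}\le C\eta$ such that $E=\Phi^{-1}(\mathbf C)$ a.e. in $B_{r_0}$.

**Remark 1.8.** The wells may be degenerate, and the connections between them need not be unique or non-degenerate. The exponents $\alpha$ and $\beta$ are not claimed to be optimal.

Section 2 bounds the distance from a cone by the energy $\mathcal E$, and Section 3 proves the reverse inequality. Section 4 classifies homogeneous solutions of the linearized problem. Section 5 contains the epiperimetric-type inequality, from which Section 6 derives an energy decay estimate and Theorem 1.7. Theorems 1.5 and 1.6 are proved in Section 7. They use Appendix A, where minimizers of $J_\varepsilon$ are approximated by $\Lambda$-minimizers with $\Lambda$ a power of $\varepsilon$.

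### 1.4. Notations

- Constants $c,C>0$ depend only on $n$ and $\sigma$. In Section 7 and Appendix A they may also depend on $W$ and $M$.
- The *faces* and *edges* of $\mathbf C$ are $F_{ij}=C_i\cap C_j$ and $F_{ijl}=C_i\cap C_j\cap C_l$.
- For $J\subset I$, $\Pi_J$ is the orthogonal projection onto $\operatorname{span}\{p_i-p_j\}_{i,j\in J}$. We write $x'=\Pi_Ix$ and $x''=x-x'$. The *spine* is $\{x'=0\}$.
- We put $h_i(x)=\max_{j\in I}(p_j-p_i)\cdot x$. The *height* $h$ of $E$ equals $h_i$ on $E_i$. Thus $h=x\cdot(v_0-v)$, where $v_0$ is the map $v$ of $\mathbf C$. For an isometry $T$, the height relative to $T\mathbf C$ equals $h_i\circ T^{-1}$ on $E_i$.

The map $x'\mapsto(p_i\cdot x')_{i\in I}$ is an isomorphism onto $\mathbb R^I$ modulo constants. Raising the coordinates in $J\subset I$ to the maximal one therefore gives
$$\operatorname{dist}\Big(x,\bigcap_{i\in J}C_i\Big)\le C\max_{i\in J}h_i(x). \tag{1.6}$$
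In particular $h_i$ is comparable to $\operatorname{dist}(\cdot,C_i)$ for $i\in I$. For $i\notin I$ it is comparable to $|x'|$. Hence $\{0<h\le t\}$ lies within distance $Ct$ of the faces.

The pair consisting of the calibration defect $e$ and a bulk error such as $h$ also appears in the work of Fischer, Hensel, Laux and Simon [13] on multiphase mean curvature flow.

## 2. Density estimates and height bound

**Proposition 2.1.** There is $\varepsilon_0>0$ such that the following holds for a $\Lambda$-minimizer $E$ in $D$, whenever $\Lambda r\le\varepsilon_0$.

1. If $B_r(x)\Subset D$, then $\mu(B_r(x))\le Cr^{n-1}$.
2. For $X\in C_c^1(D;\mathbb R^n)$, $\ \big|\int(\operatorname{div}X-\nu\cdot DX\nu)\,d\mu\big|\le C\Lambda\int|X|\,d\mu$.
3. Let $J$ have one or two elements. If the phases outside $J$ have volume at most $\varepsilon_0r^n$ in $B_{2r}(x)\subset D$, then they are absent from $B_r(x)$.

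*Proof.* For (1), fill the ball with one phase. For (2), compare with the flow of $X$.

Statement (3) is the infiltration lemma of Leonardi [18], and we recall the argument. For $J=\{i,j\}$, the construction of (1.3) gives numbers $t_l\in[0,\sigma_{ij}]$ with $t_i=0$, $t_j=\sigma_{ij}$, and $|t_l-t_{l'}|<\sigma_{ll'}$ for every other pair. In $B_s(x)$, give phase $l$ to $i$ if $t_l<t$, and to $j$ otherwise. Let $U$ be the union of the phases outside $J$, and $V(s)=|U\cap B_s(x)|$. Averaging the minimality inequality over $t\in(0,\sigma_{ij})$ gives
$$c\,\mathcal H^{n-1}(\partial^*U\cap B_s(x))\le CV'(s)+\Lambda V(s).$$
For $J=\{i\}$ the same inequality follows by filling with phase $i$. The isoperimetric inequality yields $V^{(n-1)/n}\le CV'$, so $V(r)=0$ if $V(2r)\le\varepsilon_0r^n$. ∎

Fix $L\ge2$ and points $y_i$ with $B_4(y_i)\subset C_i\cap B_L$ for $i\in I$. Define
$$\omega(x,r)=r^{1-n}\int_{B_r(x)}\sqrt e\,d\mu,\qquad \Omega(x)=\int_0^{2L}\omega(x,r)\,dr .$$

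**Proposition 2.2** *(Height bound).* Decrease $\varepsilon_0$ if necessary. Let $E$ be a partition of $B_{4L}$ with $\int\sqrt e\,d\mu\le 1$. There is $z$ with $|z|\le C$ such that the height relative to $\mathbf C+z$ has the following properties.

1. $h(x)\le C\Omega(x)$ for a.e. $x\in B_1\cap\bigcup_{i\in I}E_i$ with $\sup_{r\le2L}\omega(x,r)\le\varepsilon_0$.
2. Suppose that $E$ is a $\Lambda$-minimizer, that $\Lambda$ and $\delta^2:=\int_{B_{4L}}e\,d\mu$ are small, and that the phases outside $I$ occupy at most half of $B_1$. Then, for $K\ge1$,
$$\int_{B_1}h\le C\delta^2,\qquad \int_{B_1\cap\{h>K\delta\}}h\le C(K^{-c}+\delta^c)\,\delta^2. \tag{2.1}$$

*Proof.* (1) By (1.4), $|\operatorname{curl}v|\le C\sqrt e\,\mu$. The averaged Poincaré homotopy formula on a ball [16] gives $v=\nabla\phi+w$ in $B_L$, with
$$|w(x)|\le C\int_{B_L}|x-y|^{1-n}\sqrt e\,d\mu(y).$$
Composing the two kernels, we obtain $\int_{B_L}|w(y)|\,|x-y|^{1-n}dy\le C\Omega(x)$ for $x\in B_1$.

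Let $c_j$ be the mean of $\psi_j=\phi-p_j\cdot x$ on $B_1(y_j)$. For a.e. $x\in B_1$,
$$\psi_j(x)-c_j=\frac1{|B_1|}\int_{B_1(y_j)}\int_0^1(p_j-v+w)\big(x+s(y-x)\big)\cdot(y-x)\,ds\,dy. \tag{2.2}$$
Here $y-x\in C_j$, so $(p_j-v)\cdot(y-x)\ge0$. Thus $\psi_j(x)-c_j\ge-C\Omega(x)$ for all $j\in I$.

Now let $x$ be a density point of $E_i$ as in (1). Let $a(s)$ be the fraction of the ball $B^s=x+s(B_1(y_i)-x)$ which lies outside $E_i$. For $\xi\in C_i$ we have $\xi\cdot\nu_{ij}\ge0$ for every $j$, and so
$$\partial_\xi\chi_{E_i}\ge-C|\xi|\sqrt e\,\mu .$$
Every vector from $B^{s/2}$ to $B^s$ lies in $C_i$. Integrating over these pairs of points gives
$$(1-a(s/2))\,a(s)\le C\omega(x,2Ls).$$
Since $a(0+)=0$ and $\omega\le\varepsilon_0$, induction over dyadic scales gives $a\le\frac12$, and then $a(s)\le C\omega(x,2Ls)$. By (2.2), $\psi_i(x)-c_i\le C\Omega(x)$.

Subtracting the two estimates,
$$\max_{j\in I}(p_j\cdot x+c_j)-(p_i\cdot x+c_i)\le C\Omega(x).$$
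Choose $z$ so that $c_j+p_j\cdot z$ is independent of $j$. As $|c_i-c_j|\le C$, we can take $|z|\le C$.

(2) By Proposition 2.1(1), $\omega(x,r)^2\le Cr^{1-n}\int_{B_r(x)}e\,d\mu$. By Vitali's lemma, the points with $\sup_r\omega>\varepsilon_0$ are covered by balls with $\sum r^{n-1}\le C\delta^2$. Their volume is thus at most $C\delta^{2n/(n-1)}$. The phases outside $I$ have perimeter at most $C\delta^2$, so they satisfy the same volume bound in $B_1$.

At any remaining point with $t<h\le2t$ we have $\Omega\ge ct$. Since $\omega\le\varepsilon_0$, there is a radius $r=2^{-s}\cdot2L\ge ct$ with $\omega(x,r)\ge ct\,r^{-1/4}$. For this radius,
$$\int_{B_r(x)}e\,d\mu\ge ct^2r^{n-3/2}.$$
For fixed $r$, such points are covered by $C\delta^2t^{-2}r^{3/2-n}$ balls of radius $2r$. Each ball meets $\{0<h\le2t\}$ in volume at most $Ctr^{n-1}$. Only radii with $r^{n-3/2}\le C\delta^2/t^2$ occur. These points therefore contribute at most
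$$C\delta^2\sum_r r^{1/2}\le C\delta^2(\delta/t)^c$$
to $\int h$. Sum over $t=2^sK\delta$ to get the second estimate. The first follows because $\int_{\{h\le\delta\}}h\le C\delta^2$. ∎

## 3. A Caccioppoli-type inequality

For $J\subset I$ with $|J|\ge2$, let $e^J$ and $h^J$ be the quantities $e$ and $h$ for the simplex cone defined by $(p_i)_{i\in J}$. For $|J|=1$ put $e^J=1$. By (1.3) and (1.4),
$$e\le Ce^J,\qquad |\nu-\Pi_J\nu|^2\le2e^J. \tag{3.1}$$

**Lemma 3.1.** Let $B$ be a ball of radius $r$, let $E$ be a $\Lambda$-minimizer in $2B$ with $\Lambda r\le c$, and let $J(B)=\{i\in I:C_i\cap4B\ne\emptyset\}$. Then, with $J=J(B)$,
$$\int_B\big(r^2e^J+|\nu\cdot\Pi_Jx|^2\big)\,d\mu\le C\int_{2B}h\,dx+C\Lambda r^{n+2}. \tag{3.2}$$

**Remark 3.2.** The test field below is the one used by Simon [21] near cylindrical cones. The calibration turns his estimate into a bound for the full tilt, up to the spine.

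*Proof.* We may take $r=1$, and we use induction on $|J|$.

If $J=\{i\}$, then $h\ge c$ on $2B\setminus E_i$. Proposition 2.1(1) and (3) give $\mu(B)\le C|2B\setminus E_i|$, which is (3.2).

Let $|J|\ge2$. On $2B$ we have $|\Pi_Jx|\le C$ and $h^J\le Ch$. Indeed, the two heights agree on the phases in $J$, while $h\ge c$ on those in $I\setminus J$ and $h\ge c|x'|$ on the others. We may therefore assume $J=I$. Put $H=\int_{2B}h+\Lambda$.

Cover $\frac32B\setminus\{x'=0\}$ by balls $\tilde B$ of radii $c|x'|$, whose doubles have bounded overlap in $2B$. By (1.6), $\tilde J=J(\tilde B)\ne I$ if $c$ is small. By (3.1),
$$|\nu\cdot x'|\le|\nu\cdot\Pi_{\tilde J}x|+C|x'|\sqrt{e^{\tilde J}} .$$
Summing the induction hypothesis over the cover gives
$$\int_{\frac32B}\big(|x'|^2e+|\nu\cdot x'|^2\big)\,d\mu\le CH. \tag{3.3}$$

It remains to bound $\int e\,d\mu$ on $B_{1/16}(y)$, where $y\in\frac98B$ lies on the spine. Take $y=0$. Let $\xi$ be a radial cut-off equal to $1$ on $B_{1/16}$ and supported in $B_{1/8}$. Write $\zeta=\xi^2$ and $\nabla\zeta=b\,x$, so that $|b|\le C\xi$. For $X=\zeta x'$,
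$$\operatorname{div}X-\nu\cdot DX\nu=\varphi+\zeta|\nu''|^2-b\,(\nu\cdot x)(\nu\cdot x'),\qquad \varphi=(k-1)\zeta+b|x'|^2 .$$
The cone is calibrated, hence stationary, so this identity gives $\int\varphi\operatorname{div}v_0=0$. Also $\Pi_I\nabla\varphi$ is a bounded multiple of $x'$. By (1.4),
$$\Big|\int\varphi\,d\mu-\int\varphi e\,d\mu\Big|=\Big|\int\nabla\varphi\cdot(v-v_0)\,dx\Big|\le C\int_{2B} h .$$
Now use Proposition 2.1(2), the bound $|\nu\cdot x|\le|\nu\cdot x'|+|\nu''|$, Young's inequality and (3.3). We obtain
$$\int\zeta\big((k-1)e+\tfrac12|\nu''|^2\big)\,d\mu\le CH. \tag{3.4}$$
This finishes the proof for $k\ge2$.

For $k=1$ we may assume that $H$ is small, since $\mu(B)\le C$. Then $E$ is $L^1$-close to a half-space partition, and only two phases are present near $\overline B_{1/8}$. De Giorgi's theorem [19] states that an almost minimizing set which is $L^1$-close to a half-space, with $\Lambda$ small, is locally a $C^1$ epigraph over its boundary plane. Hence $\nu\cdot\nu_{ij}>0$ and $e\le|\nu''|^2$, so (3.4) again suffices. ∎

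## 4. Homogeneous solutions of the linearized problem

Along an edge $F_{ijl}$, sums are taken cyclically over $ij$, $jl$, $li$. We have $\sum\sigma_{ij}\nu_{ij}=0$. The three outer conormals $n_{ij}$ are obtained from the $\nu_{ij}$ by one and the same quarter turn. Hence $\sum\sigma_{ij}n_{ij}=0$, and $n_{ij}\wedge\nu_{ij}$ is the same for the three faces.

**Definition 4.1.** For a ball $B$, let $\mathcal V(B)$ be the space of families $f_{ij}=-f_{ji}\in H^1(F_{ij}\cap B)$ such that
$$\sigma_{ij}f_{ij}+\sigma_{jl}f_{jl}+\sigma_{li}f_{li}=0\qquad\text{on }F_{ijl}. \tag{4.1}$$
Write $\int_{\mathbf C}=\sum_{i<j}\sigma_{ij}\int_{F_{ij}}$ and $X^\perp=(X\cdot\nu_{ij})$. We call $f\in\mathcal V(B)$ a *Jacobi field* if
$$\int_{\mathbf C}\nabla f\cdot\nabla X^\perp=0\qquad\text{for all }X\in C_c^\infty(B;\mathbb R^n). \tag{4.2}$$
The fields $Z^\perp$ with $Z(x)=Gx+b$ and $G$ skew are Jacobi fields. We call them, and $Z$, *rigid*.

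**Lemma 4.2.** In (4.2), $X^\perp$ may be replaced by any compactly supported $\varphi\in\mathcal V(B)$. Away from points where four cells meet, a Jacobi field is harmonic on the faces and smooth up to the edges, and the three conormal derivatives on $F_{ijl}$ coincide.

*Proof.* The set $Q$ of points in at least four cells has codimension at least two in each face. Let $\varrho=\operatorname{dist}(\cdot,Q)$. By the logarithmic Hardy inequality, $\varphi/(\varrho\log\varrho)\in L^2$ near $Q$. Logarithmic cut-offs therefore reduce the problem to test fields vanishing near $Q$.

Near an edge, identify the three faces with one half-space. Condition (4.1) says that one linear combination has zero trace, so smooth triples are dense. Given a smooth triple, subtract some $X^\perp$ to make it vanish on the edge. It then has the form $\varphi_{ij}=(x\cdot n_{ij})\,b_{ij}$ with $b_{ij}$ smooth. The three tensors $\nu_{ij}\otimes n_{ij}$ are linearly independent. If $G_{ij}$ are dual matrices acting on the plane normal to the edge, then $\varphi=X^\perp$ for $X=\sum b_{ij}G_{ij}x$.

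Finally, $\sum\sigma_{ij}f_{ij}$ is harmonic with zero Dirichlet data. Testing with $(\varphi/\sigma_{ij},-\varphi/\sigma_{jl},0)$ shows that $f_{ij}-f_{jl}$ has zero Neumann data. Reflection gives the remaining assertions and the usual derivative estimates. ∎

Let $n\ge3$. On the families on $\mathbf C\cap\partial B_1$ which satisfy (4.1), the Dirichlet form has discrete spectrum. Write its eigenvalues as $\lambda_s(\lambda_s+n-3)$ with $\lambda_s\ge0$, and let $\phi_s$ be orthonormal eigenfunctions. By Lemma 4.2 and finiteness of the energy, a Jacobi field in $B_1$ has an expansion
$$f=\sum_s b_s\,r^{\lambda_s}\phi_s, \tag{4.3}$$
and each term is a Jacobi field.

**Proposition 4.3.**

1. Every Jacobi field which is homogeneous of degree $\lambda\in[0,1]$ is rigid.
2. There is $\alpha_0\in(0,1)$ with the following property. For every $x_0\in\mathbb R^n$ and every Jacobi field $f$ in $B_1(x_0)$, there is a rigid $Z$ with $|DZ|+|Z(x_0)|\le C\|f\|_{L^2}$ and
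$$\int_{\mathbf C\cap B_r(x_0)}|f-Z^\perp|^2\le Cr^{n+1+2\alpha_0}\|f\|_{L^2}^2,\qquad0<r\le1. \tag{4.4}$$

*Proof.* We prove both statements by induction on $k$, in all ambient dimensions. For a cone with a single cell there is nothing to prove.

*Step 1. Affine Jacobi fields are rigid.* Let $f_{ij}=b_{ij}+g_{ij}\cdot x$ with $g_{ij}\perp\nu_{ij}$. Condition (4.1) gives $\sum\sigma_{ij}b_{ij}=0$, and shows that $\sum\sigma_{ij}g_{ij}$ has no component along the edge. Its other components vanish because the conormal derivatives coincide. Therefore
$$\sigma_{ij}b_{ij}=b\cdot(p_i-p_j),\qquad \sigma_{ij}g_{ij}=G(p_i-p_j)$$
for a vector $b$ and a linear map $G$ on the range of $\Pi_I$. The quadratic form of $G$ vanishes on all edge vectors of a simplex, so it is zero. Thus $G$ extends to a skew matrix, and $f$ is rigid. In particular, for $n=2$ every Jacobi field in a ball centered on the spine is rigid.

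*Step 2. Reduction of (1) to $n=k$.* Let $y$ be a coordinate on the spine. Difference quotients show that $\partial_yf$ is a Jacobi field of degree $\lambda-1\le0$. By (4.3) it vanishes if $\lambda<1$, and it is constant on each face if $\lambda=1$. By Step 1, $y\,\partial_yf$ is then the normal part of a rotation. After subtracting these fields, $f$ depends only on $x'$. This settles $k\le2$.

*Step 3. The case $n=k=3$.* The link consists of six arcs, and the eigenvalues are $\lambda_s^2$. Fields of degree $0$ or $1$ are affine on each face. By Step 1, the eigenvalues $0$ and $1$ both have multiplicity exactly three, for every tetrahedron.

Parametrize the arcs by $[0,1]$ and use the unknowns $\sigma_{ij}f_{ij}$. The min-max formula then shows that the eigenvalues depend continuously on the tetrahedron. The space of non-degenerate tetrahedra up to congruence is connected, so the number of eigenvalues in $(0,1)$ is constant. It suffices to treat the regular tetrahedron, whose arcs have length $\ell=\arccos(-1/3)$.

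At a vertex $a$ of the link, (4.1) says that $f=X_a\cdot\nu^{ab}$ for a unique $X_a\perp a$, where $\nu^{ab}$ is the normal of the arc $ab$. We have $\sum_b\nu^{ab}\otimes\nu^{ab}=\frac32\mathrm{Id}$ on $a^\perp$. Solving $f''+\lambda^2f=0$ on each arc, the vertex conditions for $0<\lambda\le1$ become
$$\mathsf TX=\cos(\lambda\ell)\,X,\qquad(\mathsf TX)_a=\tfrac23\sum_{b\ne a}(X_b\cdot\nu^{ab})\,\nu^{ab}.$$
The symmetric operator $\mathsf T$ acts on an eight-dimensional space and has trace zero. Its norm is at most one, because
$$\langle \mathsf TX,X\rangle=\tfrac43\sum_{\rm arcs}f(a)f(b),\qquad|X|^2=\tfrac23\sum_{\rm arcs}\big(f(a)^2+f(b)^2\big).$$
Translations give the eigenvalue $1$ three times, and rotations give $-1/3$ three times. The other two eigenvalues have sum $-2$, so both equal $-1$. Hence no degree lies in $(0,1)$.

*Step 4. The case $n=k\ge4$.* Let $0<\lambda\le1$ and $f\neq0$. Away from the origin, $\mathbf C$ coincides locally with cones having fewer cells. The induction hypothesis (2) and Lemma 4.2 give, on the unit sphere,
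$$|\nabla f|\le C,\qquad |D^2f|\le C\varrho^{\alpha_0-1},$$
with constants depending on $f$. On an edge, let $g$ be the common conormal derivative, and let $\nabla_\tau$, $\Delta_\tau$ act along the edge. By (4.1),
$$\tfrac12\sum\sigma_{ij}\,\partial_{n_{ij}}|\nabla f_{ij}|^2=\sum\sigma_{ij}\big(\nabla_\tau f_{ij}\cdot\nabla_\tau g-g\,\Delta_\tau f_{ij}\big)=0 .$$
Integrate $\Delta|\nabla f|^2=2|D^2f|^2$ over the link. Cutting off at distance $\rho$ from $Q$ costs $O(\rho^{\alpha_0})$. Since $|\nabla f|^2$ has degree $2\lambda-2$, we obtain
$$\int_{\mathbf C\cap\partial B_1}|D^2f|^2=(1-\lambda)(5-k-2\lambda)\int_{\mathbf C\cap\partial B_1}|\nabla f|^2 .$$
On the other hand, $|D^2f|\ge|D^2f\,x|=(1-\lambda)|\nabla f|$ on the sphere. If $\lambda<1$, this forces $\lambda\le4-k\le0$, a contradiction. So $\lambda=1$ and $D^2f=0$, and Step 1 applies. Fields of degree $0$ are constant on faces. This proves (1).

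*Step 5. Proof of (2).* For $x_0$ on the spine, (4.4) follows from (1), (4.3) and discreteness of the spectrum.

In general put $d=\min(|x_0'|,\frac14)$. The estimate at the nearest point of the spine gives a field $Z_1$ for which (4.4) holds when $r\ge cd$. If $|x_0'|>\frac14$, take $Z_1=0$ instead. By (1.6), the ball $B_{cd}(x_0)$ misses one cell. The induction hypothesis, applied there to $f-Z_1^\perp$, gives $Z_2$ with
$$d\,|DZ_2|+|Z_2(x_0)|\le Cd^{1+\alpha_0}\|f\|_{L^2}.$$
Then $Z=Z_1+Z_2$ satisfies (4.4) for all $r$. ∎

## 5. Epiperimetric-type inequality

**Lemma 5.1** *(Contraction of energy).* There are $\theta\in(0,\frac14)$ and $\varepsilon_1,C_1>0$ with the following property. Let $E$ be a $\Lambda$-minimizer in $B_r(x)$, and suppose that $\mathcal E=\mathcal E(x,r,O)$ satisfies
$$\mathcal E\le\varepsilon_1,\qquad \Lambda r\le\varepsilon_1\mathcal E .$$
Then there is an orthogonal $O'$ with $|O'-O|\le C_1\sqrt{\mathcal E}$ and
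$$\mathcal E(x,\theta r,O')\le\tfrac12\,\mathcal E(x,r,O).$$

**Remark 5.2.** The quantity $\Lambda r$ plays the role of the scale parameter in [12], and the calibration replaces the first variation of the half-space solution. Unlike [12], the inequality compares two scales of the same solution and involves no homogeneous extension. A two-scale form is also used in [9].

*Proof.* The constants $\theta$ and $C_1$ are fixed at the end. Suppose that the lemma fails along a sequence with $\varepsilon_1\to0$. We suppress the index and pass to subsequences freely. Normalize $x=0$, $r=4L$ and $O=\mathrm{Id}$. Then
$$\delta^2=\int_{B_{4L}}e\,d\mu\to0,\qquad\Lambda=o(\delta^2).$$

Each phase outside $I$ has perimeter $O(\delta^2)$. If these phases occupy more than half of $B_1$, one of them fills almost all of $B_1$. It then fills $B_{1/2}$ by Proposition 2.1(3), and the conclusion is trivial.

We may therefore apply Proposition 2.2(2). After a bounded translation, (2.1) holds relative to $\mathbf C$ itself, on unit balls whose centers converge to a point $x_0$. We work in $B=B_{1/2}(x_0)$.

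**Claim 1.** There are $f_{ij}=-f_{ji}$ with $\|f\|_{L^2}\le C$ such that, as measures in $B$,
$$\frac{v-v_0}{\delta}\rightharpoonup-\sum_{i<j}\sigma_{ij}f_{ij}\,\nu_{ij}\,\mathcal H^{n-1}\llcorner F_{ij}. \tag{5.1}$$

Consider a compact subset of the relative interior of $F_{ij}\cap B$. Near it, the phases other than $i,j$ have volume $O(\delta^2)$. By Lemma 3.1 with $J=\{i,j\}$, the interfaces other than $\Sigma_{ij}$ have area $O(\delta^2)$.

Put $\chi(y,s)=\chi_{E_i}(y+\delta s\nu_{ij})$. The variation of $\chi$ in $s$ is locally bounded, and its negative part is $O(\delta^2)$. Its variation in $y$ is at most $C\delta^{-1}\int\sqrt e\,d\mu+C\delta\le C$. Hence $\chi$ converges in $L^1_{\rm loc}$ to the characteristic function of an epigraph $\{s>f_{ij}(y)\}$. Where the phases $i,j$ are misplaced, $h=\sigma_{ij}\delta|s|$. Fatou's lemma and (2.1) thus give $\|f\|_{L^2}\le C$.

The set $\{h>K\delta\}$ has volume at most $C\delta/K$. The part of $\{0<h\le K\delta\}$ within a fixed distance $\rho$ of the edges has volume at most $CK\delta\rho$. Letting $\delta\to0$, then $\rho\to0$, then $K\to\infty$ proves (5.1).

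**Claim 2.** $f\in\mathcal V(B)$, and for $i,j\in I$,
$$\delta^{-1}(\nu-\nu_{ij})\,\mathcal H^{n-1}\llcorner\Sigma_{ij}\rightharpoonup-\nabla f_{ij}\,\mathcal H^{n-1}\llcorner F_{ij}. \tag{5.2}$$

Let $m_{ij}$ be the limit of $\mathcal H^{n-1}\llcorner\Sigma_{ij}$. Then $D\chi_{C_i}=\sum_{j\in I\setminus\{i\}}\nu_{ij}m_{ij}$. These vectors $\nu_{ij}$ are linearly independent, so $m_{ij}=\mathcal H^{n-1}\llcorner F_{ij}$. By (1.4), the left side of (5.2) converges to $-g_{ij}m_{ij}$, where $g_{ij}\in L^2$ and $g_{ij}\perp\nu_{ij}$.

Now $\operatorname{curl}v_0=0$ and $\operatorname{curl}v=(\nu-\nu_{ij})\wedge\nu_{ij}\,\mu$. Dividing by $\delta$ and using (5.1),
$$\operatorname{curl}\sum_{i<j}\sigma_{ij}f_{ij}\nu_{ij}\,m_{ij}=\sum_{i<j}\sigma_{ij}\,g_{ij}\wedge\nu_{ij}\,m_{ij}.$$
Inside each face this says that $\nabla f_{ij}=g_{ij}$. The right side has no part on the edges, so the boundary terms $\sum\sigma_{ij}f_{ij}\,n_{ij}\wedge\nu_{ij}$ on the left vanish. This is (4.1).

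**Claim 3.** $f$ is a Jacobi field.

For $X\in C_c^\infty(B;\mathbb R^n)$, integration by parts gives $\int\operatorname{div}X\operatorname{div}v=\int\operatorname{tr}(DX\,Dv)$. By (1.4) this reads
$$\int\big((1-e)\operatorname{div}X-\nu\cdot DX\,\nu_{ij}\big)\,d\mu=0 .$$
Subtracting it from the first variation, we get
$$\int\big(e\operatorname{div}X-\nu\cdot DX(\nu-\nu_{ij})\big)\,d\mu=O(\Lambda).$$
Divide by $\delta$ and use (5.2). The limit is (4.2).

**Claim 4.** Let $Z$ be rigid, let $T_\delta$ be its flow at time $\delta$, and let $\tilde h$ be the height relative to $T_\delta\mathbf C$. Then, for $s<\frac12$,
$$\limsup_{\delta\to0}\ \delta^{-2}\int_{B_s(x_0)}\tilde h\le\frac12\int_{\mathbf C\cap B_s(x_0)}|f-Z^\perp|^2 .$$

We have $|\tilde h-h|\le C\delta$, with $C$ depending on $Z$. So $\{h>K\delta\}$ contributes at most $CK^{-c}$, by (2.1). On its complement, $\tilde h\le CK\delta$, and $\tilde h$ vanishes outside the $CK\delta$-neighborhood of the faces. The part within distance $\rho$ of the edges thus contributes at most $CK^2\rho$.

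On the remaining part use the stretched variables of Claim 1. There $\tilde h/\delta$ converges to $\sigma_{ij}$ times the vertical distance from the graph of $Z\cdot\nu_{ij}$, on the region between that graph and the graph of $f_{ij}$. It converges to zero elsewhere. Integrating and letting $\rho\to0$, $K\to\infty$ proves the claim.

To conclude, take $Z$ from Proposition 4.3(2) and put $O'=DT_\delta$. Then $|O'-\mathrm{Id}|\le C\delta$ with a universal constant, which fixes $C_1$. Apply Lemma 3.1 to $T_\delta\mathbf C$, and use (3.1), Claim 4 and (4.4). The energy at the original center, with radius $4L\theta$ and rotation $O'$, is at most
$$C\theta^{2\alpha_0}\delta^2+o(\delta^2),$$
where $C$ is independent of $\theta$. For $\theta$ small this contradicts the failure of the lemma. ∎

## 6. An energy decay estimate and regularity of the interface

**Proposition 6.1** *(Energy decay).* There is $\alpha\in(0,\frac12)$ such that the following holds. If $E$ is a $\Lambda$-minimizer in $B_r(x)$ and $\eta^2=\mathcal E(x,r,O)+\Lambda r$ is small, then there is $O'$ with
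$$|O'-O|\le C\eta,\qquad\mathcal E(x,s,O')\le C\eta^2(s/r)^{2\alpha}\quad\text{for }0<s\le r .$$
In particular, $\mathcal E(x,s,O)\le C\eta^2$ for $0<s\le r$.

*Proof.* At radius $\theta^jr$, apply Lemma 5.1 if $\Lambda\theta^jr\le\varepsilon_1\mathcal E_j$. Otherwise keep the same rotation. In both cases
$$\mathcal E_{j+1}\le\tfrac12\mathcal E_j+C\Lambda\theta^jr,\qquad |O_{j+1}-O_j|\le C_1\sqrt{\mathcal E_j}.$$
Hence $\mathcal E_j\le C2^{-j}\eta^2$, and the rotations converge geometrically. Changing $O_j$ to $O'$ gives an energy at most $C\mathcal E_j+C|O'-O_j|^2$. Choose $\alpha$ with $\theta^{2\alpha}=\frac12$. ∎

*Proof of Theorem 1.7.* On $B_1$, every translate of $\mathbf C$ agrees with a translate by a bounded vector. Lemma 3.1 therefore gives $\mathcal E(0,\frac12,\mathrm{Id})\le C\eta^2$. For each $x\in B_{1/4}$, Proposition 6.1 provides $O_x$ with
$$|O_x-\mathrm{Id}|\le C\eta,\qquad\mathcal E(x,r,O_x)\le C\eta^2r^{2\alpha}\quad(r\le\tfrac14).$$
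It follows that $\nu=O_x\nu_{ij}$ at a.e. point of $\Sigma_{ij}\cap B_{1/4}$. By (1.3), the phases outside $I$ have no boundary in $B_{1/4}$, so they are absent there.

Let $K_i$ be the support of $\chi_{E_i}$. Let $x\in B_{1/8}$ and $r\le c$. Restart Proposition 6.1 at each $y\in B_r(x)$, with radius $2Lr$ and rotation $O_x$. This shows that $\omega(y,s)\le C\eta r^\alpha$ for $s\le2Lr$, where $\omega$ is computed for $O_x\mathbf C$. By Proposition 2.2(1), there are affine functions $\ell_i=\ell_i^{x,r}$ with gradients $O_xp_i$ such that
$$\max_{j\in I}\ell_j-\ell_i\le C\eta r^{1+\alpha}\qquad\text{on }K_i\cap B_r(x). \tag{6.1}$$

**Claim 1.** If $K_i$ meets $B_r(x)$ for every $i\in J$, where $|x|+r\le c$, then $K_J:=\bigcap_{i\in J}K_i$ meets $B_{Cr}(x)$.

Apply (6.1) at scale $Cr$. By (1.6), the cells of the model indexed by $J$ have a common point $x_1$ within distance $Cr$ of $x$. Each of these cells contains a ball of radius $cr$ in $B_{r/2}(x_1)$. Since $\eta$ is small, (6.1) shows that every $K_i$, $i\in J$, meets $B_{r/2}(x_1)$. Iterating gives a convergent sequence of centers, whose limit lies in $K_J$.

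**Claim 2.** For $x,y\in K_i\cap K_j$ near the origin,
$$|O_x\nu_{ij}\cdot(y-x)|\le C\eta|x-y|^{1+\alpha},\qquad|O_x\nu_{ij}-O_y\nu_{ij}|\le C\eta|x-y|^\alpha .$$

Put $r=2|x-y|$ and $t=C\eta r^{1+\alpha}$. The first inequality follows from (6.1). Moreover, in $B_r(x)$ the plane through $x$ with normal $O_x\nu_{ij}$ separates $K_i$ from $K_j$ up to an error $t$.

By (6.1) at $y$, every point of $y+O_y(F_{ij}\cap B_{r/4})$ is within $Ct$ of both $K_i$ and $K_j$. This piece of a face is therefore within $Ct$ of the plane. Both normals are close to $\nu_{ij}$, so the second inequality follows.

**Claim 3.** There are $w_i\in C^{1,\alpha}(\mathbb R^n)$ with $\|\nabla w_i-p_i\|_{C^{0,\alpha}}\le C\eta$ such that, near the origin,
$$w_i=w_j,\qquad\nabla(w_i-w_j)=O_x(p_i-p_j)\qquad\text{at every }x\in K_i\cap K_j. \tag{6.2}$$

Let $S_s$ be the set of points in at least $s+1$ of the $K_i$. Start with $w_i=\ell_i^{0,c}$. We arrange (6.2) on $S_s\cap\overline B_{r_s}$ successively for $s=k,\dots,1$, where $r_s$ is a small fixed multiple of $r_{s+1}$.

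For each $J$ with $s+1$ elements, fix $j\in J$. For $i\in J$, define a first-order jet on $S_s\cap\overline B_{r_s}$ by
$$\big(-(w_i-w_j),\ O_x(p_i-p_j)-\nabla(w_i-w_j)\big)\quad\text{on }K_J,$$
and by zero elsewhere. It vanishes on $S_{s+1}$, by the previous step.

For two points of $K_J$, Whitney's $C^{1,\alpha}$ conditions hold with constant $C\eta$, by Claim 2. If $x\in K_J$ and $y\in S_s\setminus K_J$, then $y$ lies in some $K_l$ with $l\notin J$. Claim 1 gives a point of $K_J\cap S_{s+1}$ within $C|x-y|$ of $x$. The jet vanishes there, so the conditions hold for $x,y$ as well.

Extend each jet by Whitney's theorem and add it to the corresponding $w_i$. A point of $S_s\setminus S_{s+1}$ belongs to exactly one $K_J$, so (6.2) now holds on $S_s\cap\overline B_{r_s}$. This proves the claim.

Define $\Phi$ by $\Phi(x)''=x''$ and $(p_i-p_j)\cdot\Phi=w_i-w_j$. Then $\|D\Phi-\mathrm{Id}\|_{C^{0,\alpha}}\le C\eta$. By (6.2), the partition $\Phi(E)$ has $e\equiv0$ in a ball of fixed radius about $\Phi(0)$. Proposition 2.2(1), which does not use minimality, shows that it is a translate of $\mathbf C$ in a smaller ball. Composing $\Phi$ with a translation completes the proof. ∎

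## 7. Existence of junction solutions and uniqueness of the blow-down limit

For a minimizer $\mathbf u$ of $J$ and an isometry $T$, put
$$b(y,r,T)=r^{-n}\int_{B_r(y)}|\mathbf u-\mathbf a_{T\mathbf C}|\,dx,\qquad b(y,r)=\inf_Tb(y,r,T).$$

**Lemma 7.1.** There are $\eta_1,R_*>0$ and $\beta\in(0,1)$ with the following property. If $\mathbf u$ is a minimizer in $B_R$ with $R\ge R_*$ and $b(0,R)\le\eta_1$, then
$$b(y,r)\le C(r/R)^\alpha+Cr^{-\beta}\qquad\text{for }y\in B_{cR},\ 1\le r\le cR .$$

*Proof.* After rescaling, Proposition A.1 approximates $\mathbf u$ by an almost minimizing partition which satisfies the hypothesis of Theorem 1.7. By (6.1),
$$b(y,r)\le C(r/R)^\alpha+C(R/r)^nR^{-c_1}.$$
Put $\gamma=c_1/(n+1)$. Then $b(y,r)\le C(r/R)^\alpha$ for $R^{1-\gamma}\le r\le cR$.

Let $R_s=R^{(1-\gamma/2)^s}$. If $R_*$ is large, then $b(y,R_1)\le\eta_1$, and we can repeat the argument at $y$ as long as $R_s\ge R_*$. For $R_{s+2}\le r\le R_{s+1}$ it gives
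$$b(y,r)\le CR_s^{-\alpha\gamma/2}\le Cr^{-\alpha\gamma/2}.$$
Radii below $R_*$ are covered by increasing $C$. ∎

**Lemma 7.2.** Let $\mathcal L_T$ be the family of affine functions $(p_i-p_j)\cdot T^{-1}x$, $i,j\in I$. Suppose that the spine of $T\mathbf C$ meets $B_{r/4}(y)$ and that
$$t=r^{-n}\int_{B_r(y)}|\mathbf a_{T\mathbf C}-\mathbf a_{T'\mathbf C}|$$
is small. Then $|\mathcal L_T-\mathcal L_{T'}|\le Ctr$ on $B_r(y)$.

*Proof.* Fix $i,j$. There is a ball of radius $cr$ in $B_r(y)$, centered on $TF_{ij}$, in which $T\mathbf C$ consists of two half-balls. The cells $T'C_i$ and $T'C_j$ lie on opposite sides of the plane of $T'F_{ij}$. So the two corresponding half-spaces differ by volume at most $Ctr^n$ in this ball. Their defining functions have gradients of the same length $\sigma_{ij}$, and the estimate follows. ∎

**Lemma 7.3.** Let $\mathbf u$ be entire, with $b(0,r)\le C_2r^{-\beta}$ for $r\ge1$. There are $\eta_2,r_*>0$, depending on $C_2$, with the following property. If $b(0,\bar r,T_0)\le\eta_2$ for some $\bar r\ge r_*$, and the spine of $T_0\mathbf C$ contains $0$, then (1.5) holds for $O\mathbf C$ with some orthogonal $O$.

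*Proof.* Let $r_s=2^s\bar r$. For $s\ge1$ choose $T_s$ with $b(0,r_s,T_s)\le2C_2r_s^{-\beta}$, and write $\mathcal L_s=\mathcal L_{T_s}$. Put $t_0=\eta_2+\bar r^{-\beta}$ and $t_s=r_s^{-\beta}$ for $s\geq1$. As long as $|\mathcal L_s(0)|\le cr_s$, Lemma 7.2 gives
$$|\nabla\mathcal L_{s+1}-\nabla\mathcal L_s|\le Ct_s,\qquad\frac{|\mathcal L_{s+1}(0)|}{r_{s+1}}\le\frac12\frac{|\mathcal L_s(0)|}{r_s}+Ct_s .$$
The second inequality preserves this condition and gives $|\mathcal L_s(0)|=O(r_s^{1-\beta})$. By the first, $\nabla\mathcal L_s$ converges at the rate $r_s^{-\beta}$, and its limit equals $\nabla\mathcal L_O$ for some orthogonal $O$. Since $\mathcal L_T$ determines $T\mathbf C$, estimate (1.5) follows. ∎

*Proof of Theorem 1.6.* Apply Lemma 7.1 along the given sequence $R\to\infty$. This gives $b(0,r)\le Cr^{-\beta}$ for all $r\ge1$. Lemma 7.3 applies at any sufficiently large radius of the sequence. The resulting cone must be $\mathbf C$. ∎

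*Proof of Theorem 1.5.* Take a recovery sequence for $\mathbf a_{\mathbf C}$ in $B_2$, bounded by $M$. Minimize $J_\varepsilon$ among the maps which agree with it outside $B_1$. By (1.2), the minimizers can be taken bounded by $M$.

Any limit partition $E$ equals $\mathbf C$ outside $B_1$ and satisfies
$$P(E;B_2)\le P(\mathbf C;B_2)=\int_{B_2}\operatorname{div}v .$$
So $e\equiv0$. Extending $E$ by $\mathbf C$ and applying Proposition 2.2(1) at a large scale gives $E=\mathbf C$. After rescaling, we have minimizers of $J$ in $B_R$ with $b(0,R,\mathrm{Id})\to0$ as $R\to\infty$.

We now follow the junction down to a fixed scale. Fix a small $t>0$. By Lemma 7.1, there are $\vartheta>0$ and $\bar r\ge r_*$, independent of $R$, such that
$$b(y,r)<t\qquad\text{for }|y|\le\vartheta R,\ \bar r\le r\le\vartheta R .$$
Start with $y=0$, $T=\mathrm{Id}$ and $r=2^s\bar r\in[\vartheta R/2,\vartheta R]$.

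Suppose that the spine of $T\mathbf C$ contains $y$ and $b(y,r,T)\le2^nt$. Choose $T'$ with $b(y,r,T')\le t$. By Lemma 7.2, the spine of $T'\mathbf C$ contains a point $y'$ with $|y'-y|\le Ctr\le r/2$. Hence $b(y',r/2,T')\le2^nt$. Repeat this until $r=\bar r$, and translate the last center to the origin.

The translated minimizers have locally bounded energy. A subsequence converges in $L^1_{\rm loc}$ and weakly in $H^1_{\rm loc}$, and the usual cut-off comparison shows that the limit $\mathbf u$ is an entire minimizer. It satisfies $b(0,r)\le Cr^{-\beta}$, with $C$ independent of $t$. It also satisfies $b(0,\bar r,T_0)\le2^nt$ for a cone whose spine contains $0$. For $t$ small, Lemma 7.3 applies. An orthogonal change of variables gives (1.5). ∎

**Corollary 7.4.** Suppose that $N=2$ and $n\le7$, or that all $\sigma_{ij}$ are equal and $n\le3$. Then every entire minimizer has a unique blow-down limit.

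*Proof.* A blow-down limit is an entire minimizing partition. By the monotonicity formula it has a tangent cone at infinity, which is again a blow-down limit of $\mathbf u$ by a diagonal argument. This cone has a single phase or is a simplex cone. In the first case of the statement this is Simons' theorem [19], and in the second it is Taylor's classification [22].

For a simplex cone, apply Theorem 1.6. For a single phase $i$, Step 1 of Lemma A.2, with $i=j$, shows that all large balls are of type $\{i\}$. By Proposition 2.1(3), every blow-down limit then equals $\mathbf a_i$. ∎

## Appendix A. Approximation by almost minimizing partitions

**Proposition A.1.** There is $c_1\in(0,1)$ with the following property. Let $\mathbf u$ be a minimizer of $J_\varepsilon$ in $B_4$, with $|\mathbf u|\le M$ and $\varepsilon$ small. Then there is a $\Lambda$-minimizer $F$ in $B_1$ with
$$\Lambda+\|\mathbf u-\mathbf a_F\|_{L^1(B_1)}\le C\varepsilon^{c_1}.$$

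The penalization in the proof is in the spirit of the selection principle [10]. Transferring regularity through an approximation with a power rate, as in Section 7, is familiar from homogenization [6].

We use three standard facts.

*Energy bound.* Comparison with the harmonic replacement bounds the energy of a minimizer by $C\varepsilon^{n-1}$ on interior balls of radius $\varepsilon$. Cutting off to a well across a layer of width $\varepsilon$ then gives $J_\varepsilon(\mathbf u;B_r)\le Cr^{n-1}$ for $r\ge\varepsilon$.

*Gluing.* Let $\mathbf u$ be a minimizer, and let $\tilde{\mathbf u}$ be bounded by $M$ with bounded energy. Interpolate between them across the best layer of width $\varepsilon$ in $S=B_{R-\kappa}\setminus B_{R-2\kappa}$, where $\kappa\ge\varepsilon$. This gives
$$J_\varepsilon(\mathbf u;B_{R-2\kappa})\le J_\varepsilon(\tilde{\mathbf u};B_{R-\kappa})+C\kappa^{-1}\big(\varepsilon+\|\mathbf u-\tilde{\mathbf u}\|_{L^1(S)}^{\gamma_0}\big). \tag{A.1}$$

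*Compactness.* Baldo's theorem [7], in its form without a mass constraint, states the following on a ball. Uniformly bounded maps with bounded $J_\varepsilon$ are precompact in $L^1$ as $\varepsilon\to0$, their limits have the form $\mathbf a_E$, and $J_\varepsilon$ $\Gamma$-converges to $P$. With (A.1), limits of minimizers are minimizing partitions. The same is true of limits of $\Lambda$-minimizers as $\Lambda\to0$.

Fix a small $\eta_3>0$. A ball has *type* $\{i,j\}$ if the mean of $\operatorname{dist}(\mathbf u,\{\mathbf a_i,\mathbf a_j\})$ on it is at most $\eta_3$.

**Lemma A.2.** There is $L_0$ with the following property. Let $\mathbf u$ be a minimizer of $J_\varepsilon$ in $B_2$. Alternatively, let $\varepsilon=0$ and $\mathbf u=\mathbf a_E$ for an $L_0^{-1}$-minimizer $E$ in $B_2$. Let $L_0\varepsilon<\rho\le c$.

Then there is a union $\mathcal T$ of at most $C\rho^{1-n+c}$ balls of radius $\rho$ such that the following holds for each $x\in B_1\setminus\mathcal T$. All balls $B_s(y)$ with $y\in B_\rho(x)$ and $L_0\varepsilon<s\le\rho$ have a common type.

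*Proof.* *Step 1.* Suppose that $B_r(x)$ has type $\{i,j\}$ and $r\ge L_0\varepsilon$. By compactness and Proposition 2.1(3), $B_s(y)$ has the same type for $y\in B_{r/4}(x)$ and $r/16\le s\le r/4$, provided that $L_0$ is large. By iteration this holds for all $L_0\varepsilon<s\le r/4$.

*Step 2.* For a minimizing partition, consider the points which have no neighborhood containing at most two phases. They form a closed set. This set is $\mathcal H^{n-1}$-null by Proposition 2.1(3), because $\mathcal H^{n-1}$-a.e. point is a density point of one phase or lies on some $\Sigma_{ij}$ [4, Theorem 4.17].

By compactness there is thus $\vartheta>0$ such that, for $L_0$ large and $r\ge L_0\varepsilon$, a ball $\overline B_r(x)$ whose double lies in the domain has a finite cover with the following properties. The centers lie in $\overline B_r(x)$, and the radii $r_l$ lie in $[\vartheta r,r/10]$. Each ball is either *good*, meaning that its eightfold dilate has a type, or *bad*. Finally,
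$$\sum_{\rm bad}r_l^{n-1}\le\tfrac12r^{n-1}.$$

*Step 3.* Repeat Step 2 on every bad ball of radius larger than $\rho/\vartheta$. A bad ball is left undivided only after at least $c|\log\rho|$ generations. The undivided balls have radii comparable to $\rho$ and satisfy $\sum r_l^{n-1}\le C\rho^c$. They give $\mathcal T$. On the good balls, apply Step 1. ∎

*Proof of Proposition A.1.* Let $R\in[2,3]$.

*Step 1. From $\mathbf u$ to a partition.* We construct $E$ with
$$P(E;B_R)\le J_\varepsilon(\mathbf u;B_R)+C\varepsilon^c,\qquad\|\mathbf u-\mathbf a_E\|_{L^1(B_R)}\le C\varepsilon^c. \tag{A.2}$$

Let $\rho=\varepsilon^{1/(q+2)}$, and take $\mathcal T$ from Lemma A.2, applied on finitely many balls covering $\overline B_3$. Put $\varphi_i=d(\mathbf u,\mathbf a_i)$. Then $|\nabla\varphi_i|$ is bounded by the energy density. By (1.2), the set $\{\operatorname{dist}(\mathbf u,A)>\rho\}$ has volume at most $C\varepsilon\rho^{-q}=C\rho^2$ in $B_{7/2}$.

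By the coarea formula, there is a level $t_0$ between $\frac14\min\sigma_{ij}$ and $\frac12\min\sigma_{ij}$ for which all sets $\{\varphi_l<t_0\}$ have bounded perimeter. Let
$$U_{ij}=\bigcup_{l\ne i,j}\{\varphi_l<t_0\}.$$
If $\eta_3$ is small, $U_{ij}$ fills at most half of any ball of type $\{i,j\}$. For $x\notin\mathcal T$ with type $\{i,j\}$, the relative isoperimetric inequality at scale $2L_0\varepsilon$ therefore gives
$$|U_{ij}\cap B_\rho(x)|\le C\varepsilon\,\mathcal H^{n-1}(\partial^*U_{ij}\cap B_{2\rho}(x)).$$

Take a grid of cubes $Q$ of side $\rho/(4\sqrt n)$. Call $Q$ good if its center is not in $\mathcal T$, and let $\{i,j\}$, $i\ne j$, be its type. For $t\in(C\rho,1-C\rho)$, partition $2Q$ into phase $i$ on $\{\varphi_i<t\sigma_{ij}\}$ and phase $j$ elsewhere. This selects the well nearest to $\mathbf u$, except on sets whose volumes add up to at most $C\rho^2$.

Shift the grid by a vector $\xi$ with $Q+\xi\subset 2Q$. Use these partitions on the shifted good cubes and phase $1$ on the others. Average over $t$ and $\xi$. The contributions to the perimeter are:

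- at most $(1+C\rho)J_\varepsilon(\mathbf u;B_R)$ inside the good cubes, by the coarea formula;
- at most $C\rho^2/\rho$ on faces between good cubes;
- at most $C\rho^c$ on the boundaries of the other cubes.

Some choice of $t$ and $\xi$ therefore gives (A.2).

*Step 2. From a partition to a map.* Let $F$ be a $K$-minimizer in $B_R$ with bounded perimeter, where $2\le K\le\varepsilon^{-c}$ and $c$ is small. We construct $\tilde{\mathbf u}$ on $D=B_{R-1/K}$ with
$$J_\varepsilon(\tilde{\mathbf u};D)\le P(F;B_R)+C\varepsilon^c,\qquad\|\tilde{\mathbf u}-\mathbf a_F\|_{L^1(D)}\le C\varepsilon^c. \tag{A.3}$$

Now let $\rho=\varepsilon^{1/(q+5)}$. Take a curve in $\overline B_M$ from $\mathbf a_i$ to $\mathbf a_j$ of $d$-length at most $\sigma_{ij}+\rho$. For each ball $B_\rho(\mathbf a_l)$ that it meets, replace the part between first entry and last exit by a segment. The new curve has $d$-length at most $\sigma_{ij}+C\rho$ and Euclidean length at most $C\rho^{-q/2}$.

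Run through it with speed $(2W+\rho^{q+2})^{1/2}$. This gives a profile $\gamma_{ij}$, constant for $|s|\ge C\rho^{-1-q}$, with
$$|\gamma_{ij}'|\le C,\qquad \int_{\mathbb R}\tfrac12|\gamma_{ij}'|^2+W(\gamma_{ij})\le\sigma_{ij}+C\rho .$$

Apply Lemma A.2 on balls of radius $c/K$ covering $D$. We get a union $\mathcal T$ of at most $CK^2\rho^{1-n+c}$ balls of radius $\rho$. For $x\notin\mathcal T$, the ball $B_\rho(x)$ contains at most two phases $i<j$.

Let $g_l$ be the mollification of $\chi_{F_l}$ at scale $\rho/2$, and let $\mathfrak m=(\rho^2+\frac12\sum_l|\nabla g_l|^2)^{1/2}$. Then $\mathfrak m\le C/\rho$ and $|\nabla\mathfrak m|\le C\rho^{-3}\mathfrak m$. For $t\in(\rho,1-\rho)$, define on $D\setminus\mathcal T$
$$\mathbf u_t=\gamma_{ij}(s),\qquad s=\frac{g_j-t}{\varepsilon\mathfrak m}.$$
This is well defined, since $\mathbf u_t=\mathbf a_l$ wherever $g_l=1$.

On the non-constant part of the profile, $\varepsilon|\nabla s|\le1+C\rho$. Since $|dt|=\varepsilon\mathfrak m\,|ds|$, the average over $t$ of the energy density is at most $(\sigma_{ij}+C\rho)\mathfrak m$. Moreover $\sigma_{ij}|\nabla g_j|$ is bounded by the mollified perimeter measure of $F$. So the average energy is at most $P(F;B_R)+C\rho$.

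The average of $\|\mathbf u_t-\mathbf a_F\|_{L^1}$ is at most $C\rho$. Choose $t$ for which the energy plus $\rho^{-1/2}$ times this norm does not exceed its average. Finally, interpolate to $\mathbf a_1$ across a layer of width $\varepsilon$ around $\mathcal T$. Since $|\nabla\mathbf u_t|\le C/\varepsilon$, this costs at most $CK^2\rho^c$. This proves (A.3).

*Step 3. Penalization.* Let $\kappa=\varepsilon^{2c_1}$ and $K=\kappa^{-2/\gamma_0}$. Take $c_1$ so small that Step 2 applies and the errors in (A.2) and (A.3) are at most $C/K$. Choose $R$ with $J_\varepsilon(\mathbf u;B_R\setminus B_{R-2\kappa})\le C\kappa$, and take $E$ from Step 1.

Let $F$ minimize, among all partitions of $B_R$,
$$P(F;B_R)+\sqrt\kappa\,|\{F\ne E\}\cap B_1|+K\,|\{F\ne E\}\setminus B_1| .$$
Then $F$ is a $K$-minimizer in $B_R$ and a $\sqrt\kappa$-minimizer in $B_1$. Comparison with $E$ gives $|\{F\ne E\}\setminus B_1|\le C/K$.

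Take $\tilde{\mathbf u}$ from Step 2. By (A.1), (A.2) and (A.3),
$$P(E;B_R)\le J_\varepsilon(\mathbf u;B_{R-2\kappa})+C\kappa\le P(F;B_R)+C\kappa .$$
Comparing $F$ with $E$ once more gives $\sqrt\kappa\,|\{F\ne E\}\cap B_1|\le C\kappa$. Together with (A.2), this proves the proposition with $\Lambda=\sqrt\kappa$. ∎
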